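# Maps that are additive up to bounded rank: the Kazhdan–Ziegler problem in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study matrix-valued maps $f$ on a group for which $f(a+b)-f(a)-f(b)$ always has rank at most $c$. Kazhdan and Ziegler asked whether such a map on the integers, with complex entries, lies within bounded rank of an additive map. Earlier answers cover diagonal matrices, and symmetric matrices with $c=1$. We answer the question affirmatively in full: over any field of characteristic zero, $f(a)-af(1)$ has rank at most $206c$. For complex operators we obtain the bound $309c$ on every countable abelian group. The linear dependence on $c$ is optimal. Our approach treats the values of $f$ as a double-matched family of matrices and discounts their joint row and joint column structures simultaneously. What remains has large principal angles on both sides, and so cannot cancel in a sum. We also obtain an average-case version for all finite groups, and show that no such bound holds for free groups.

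## 1 Introduction

Stability problems ask whether an approximate solution of an equation is close to an exact one. Here the equation is additivity, and the size of an error is its rank. For a map $f$ from a group $G$ to a space of matrices, define the defect
$$\delta(a,b)=f(a+b)-f(a)-f(b).$$
A motivating example is an additive map whose values are each corrupted by an arbitrary matrix of rank $r$. Its defect has rank at most $3r$. Our goal is the converse: to recover an additive map from a bound on the rank of the defect, with an error that does not depend on the size of the matrices.

Several results of this kind are known. Hyers (1941) treated defects that are bounded in a Banach norm. Blum, Luby and Rubinfeld (1993) treated defects that vanish for most pairs. Kazhdan and Ziegler (2018) introduced the rank version, and proved a bound when the field is finite and $G$ is a vector space of countable dimension over it. They raised the following question, which we give in the form used by Draisma et al. (2022).

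> Is there a function $C(c)$ such that, for every $n$ and every $f:\mathbb Z\to\mathbb C^{n\times n}$ with $\operatorname{rank}\delta(a,b)\le c$ for all $a,b$, some matrix $M$ satisfies $\operatorname{rank}(f(a)-aM)\le C(c)$ for all $a$?

The classical arguments do not carry over. Rescaling does not reduce rank, and an average of rank-one matrices can be the identity. A majority vote fails because a rank-one error can change every entry. Repeated doubling gives only a bound of order $c\log|a|$.

Two special cases have been settled. Draisma et al. (2022) obtained $C(c)=28c$ for diagonal matrices, where rank is Hamming weight. Seynnaeve, Tairi and Vargas (2023) obtained the bound $2$ for symmetric matrices with $c=1$. We are not aware of an earlier bound for general complex matrices.

In this work we settle the question, by an argument that shares a viewpoint with multi-view data analysis. Yuan and Gaynanova (2021) observed that matrices matched by both rows and columns have two joint structures, one in each direction. They detect both through principal angles and impose them on one and the same signal. The values of $f$ form such a double-matched family, and our proof treats rows and columns together in three ways. First, we bound the rank of a sum of three matrices from below in terms of their row overlaps and column overlaps. Second, we formulate an optimization problem that fits an additive map while discounting both joint structures, so that both overlaps are small. Third, we remove one joint column space and one joint row space to pass from approximate to exact rank.

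Section 2 states the main theorem and describes the construction. Section 3 gives examples that delimit the result. Section 4 applies the construction to the integers and to finite groups, and Section 5 discusses what remains open. Proofs are in the Supplement.

## 2 Method

### 2.1 Notation

For $Z\in\mathbb C^{n\times p}$, we write $Z^*$ for the conjugate transpose, $\|Z\|$ for the spectral norm and $\|Z\|_F$ for the Frobenius norm. The singular values are $\sigma_1(Z)\ge\sigma_2(Z)\ge\cdots$, padded with zeros. We let $N_\eta(Z)$ be the number of singular values exceeding $\eta$, so $N_0$ is the rank. Weyl's inequality gives
$$N_{\eta+\eta'}(Z+Z')\le N_\eta(Z)+N_{\eta'}(Z'). \tag{1}$$
We set $\ell(Z)=\log\det(I+Z^*Z)\ge 0$ and
$$S(Z)=Z(I+Z^*Z)^{-1},\qquad A(Z)=S(Z)^*Z,\qquad B(Z)=ZS(Z)^*.$$
If $Z=\sum_j\sigma_ju_jv_j^*$ is a singular value decomposition, then
$$S=\sum_j\frac{\sigma_j}{1+\sigma_j^2}u_jv_j^*,\qquad A=\sum_j\frac{\sigma_j^2}{1+\sigma_j^2}v_jv_j^*,\qquad B=\sum_j\frac{\sigma_j^2}{1+\sigma_j^2}u_ju_j^*.$$
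Hence $A$ and $B$ are positive semidefinite and even in $Z$, while $S$ is odd, and
$$\operatorname{tr}A=\operatorname{tr}B,\qquad \|A\|_F=\|B\|_F,\qquad \|S\|_F^2=\operatorname{tr}A-\|A\|_F^2. \tag{2}$$
We view $A$ and $B$ as soft projectors onto the row space and the column space. As $t\to\infty$, $\operatorname{tr}\{A(tZ)A(tZ')\}$ tends to the sum of squared cosines of the principal angles between the row spaces of $Z$ and $Z'$. The same holds for $B$ and the column spaces.

### 2.2 Model

We call $f$ *$c$-additive* if $\operatorname{rank}\delta(a,b)\le c$ for all $a,b\in G$. A $0$-additive map is a homomorphism, so we take $c$ to be a positive integer unless stated otherwise.

**Theorem 1.** *Let $G$ be a countable abelian group, and let $V,W$ be complex vector spaces of any dimension. For every $c$-additive $f:G\to\operatorname{Hom}(V,W)$ there is a homomorphism $\chi:G\to\operatorname{Hom}(V,W)$ such that*
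$$\operatorname{rank}(f(a)-\chi(a))\le309c\qquad\text{for all }a\in G.$$

The main case is $f:G\to\mathbb C^{n\times p}$ with $G=\mathbb Z^d\times\Gamma$ and $\Gamma$ finite, and we assume this for the rest of Section 2. We write $\Gamma$ additively, but it need not be commutative. Homomorphisms $G\to\mathbb C^{n\times p}$ have the form $\chi(a)=\sum_{i=1}^da_iM_i$, where $a_1,\dots,a_d$ are the integer coordinates of $a$.

We examine $f$ at random points. Fix $m\ge1$. Let $\xi\in G$ have $d$ independent $\mathrm{Binomial}(m,1/2)$ coordinates and an independent uniform $\Gamma$-component. Take independent copies $\xi_1,\xi_2,\xi_3$ and set
$$x=\xi_1-\xi_2,\qquad y=\xi_2-\xi_3,\qquad\text{so that}\qquad x+y=\xi_1-\xi_3. \tag{3}$$
These three elements have the same finitely supported distribution.

### 2.3 Estimation

We construct $\chi$ in three steps.

**Step 1: Relate rank to overlap.** Show that three matrices can have a low-rank sum only if their row spaces, their column spaces or their matrices $S$ are correlated.

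**Step 2: Discount joint structure.** Choose a homomorphism, a row scaling and a column scaling that make all three correlations small.

**Step 3: Recover an exact homomorphism.** Pass from average to pointwise bounds, and from small singular values to exact rank.

#### 2.3.1 Relation between rank and overlap

The first lemma is deterministic. Its right-hand side involves the matrices only two at a time, so its expectation depends only on pairwise distributions.

**Lemma 1.** *Given $Z_1,Z_2,Z_3\in\mathbb C^{n\times p}$, let $A_i=A(Z_i)$, $B_i=B(Z_i)$ and $S_i=S(Z_i)$. Then*
$$9\operatorname{rank}\Big(\sum_iZ_i\Big)\ \ge\ 9\sum_i\|A_i\|_F^2+4\Big\|\sum_iS_i\Big\|_F^2-\Big\|\sum_iA_i\Big\|_F^2-4\Big\|\sum_iB_i\Big\|_F^2 .$$

The two negative terms contain the row overlaps and the column overlaps, which is why we control both directions at once. The next lemma bounds the terms under the sampling scheme (3). Its constants do not depend on $d$, $m$ or $\Gamma$.

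**Lemma 2.** *Let $\varphi$ be a matrix-valued function on $G$.*

(a) $\ \mathbb E\|\varphi(x)+\varphi(y)+\varphi(x+y)\|_F^2\le\frac92\big(\mathbb E\|\varphi(x)\|_F^2+\|\mathbb E\varphi(x)\|_F^2\big)$.

(b) *If $\mathbb E[x_i\varphi(x)]=0$ for $i=1,\dots,d$, then* $\ \mathbb E\|\varphi(x)+\varphi(y)-\varphi(x+y)\|_F^2\ge\mathbb E\|\varphi(x)\|_F^2$.

#### 2.3.2 Discounting of joint structure

In the angle-based analysis of Feng et al. (2018), joint directions correspond to large eigenvalues of an averaged projector. We want $\mathbb EA$ and $\mathbb EB$ to have no such eigenvalues. To this end we allow rows and columns to be shrunk, at a price. For $T>1$, consider
$$
\begin{aligned}
\underset{t,X,Y,\chi}{\text{minimize}}\quad &J=\mathbb E\,\ell\big(tX\{f(x)-\chi(x)\}Y\big)-\tfrac16\log|\det X\det Y|-\tfrac{17c}{2}\log t\\
\text{such that}\quad&1\le t\le T,\quad X\in GL_n(\mathbb C),\quad Y\in GL_p(\mathbb C),\quad \|X\|\le1,\quad \|Y\|\le1,
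\end{aligned}\tag{4}
$$
where $\chi$ ranges over homomorphisms. The parameter $t$ magnifies the residual, and the last term rewards magnification.

**Lemma 3.** *For every real $c>0$, problem (4) has a minimizer. At any minimizer, $Z(a)=tX\{f(a)-\chi(a)\}Y$ satisfies:*

(a) $\ \mathbb EA(Z(x))\preceq I/12$ *and* $\ \mathbb EB(Z(x))\preceq I/12$;

(b) $\ \mathbb E[x_iS(Z(x))]=0$ *for* $i=1,\dots,d$;

(c) *if $t<T$, then* $\ \mathbb E\operatorname{tr}A(Z(x))\ge17c/4$.

Parts (a) and (b) supply what Step 1 needs. They force the trace in (c) below $17c/4$, so the magnification never stops short of $T$.

**Proposition 1.** *Suppose that $\mathbb E\operatorname{rank}\delta(x,y)\le c$ for a real $c>0$. Then every minimizer of (4) has $t=T$ and satisfies*
$$\mathbb E\,\ell\big(T\{f(x)-\chi(x)\}\big)\le102c\log T+12\,\mathbb E\,\ell(f(x)).$$

**Remark 1.** Under the assumption of Proposition 1, the optimal $X$ and $Y$ each have fewer than $51c$ singular values below one. The shrunken directions play the roles of the joint column space and the joint row space of Yuan and Gaynanova (2021). On their orthogonal complements, $X$ and $Y$ are isometries.

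**Remark 2.** Problem (4) draws on several known ideas. Rescaling to isotropic position appears in Forster (2002), and two-sided scaling in Gurvits (2004). Barak et al. (2011) and Dvir and Hu (2016) use scaling to turn linear dependence into correlation in Sylvester–Gallai problems. The objective resembles the location and scatter M-estimators of Kent and Tyler (1991).

#### 2.3.3 Recovery of an exact homomorphism

As $T$ grows, $\ell(TZ)/(2\log T)$ counts the singular values of $Z$ that are not small. Combining this with the self-correction argument of Blum, Luby and Rubinfeld (1993) gives a pointwise statement.

**Proposition 2.** *If $f$ is $c$-additive, there are homomorphisms $\chi_1,\chi_2,\dots$ such that, for every $a\in G$,*
$$\sigma_{103c+1}\big(f(a)-\chi_m(a)\big)\to0\qquad\text{as }m\to\infty.$$

The sequence $\chi_m$ may be unbounded, so we cannot yet take a limit. We show that its unbounded part is confined to one joint column space and one joint row space. The proof is a quantitative form of the maximal-rank argument of Flanders (1962).

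**Lemma 4.** *Let $L_m:\mathbb C^d\to\mathbb C^{n\times p}$ be linear maps with $\sup_m\sigma_{r+1}(L_m(a))<\infty$ for every $a\in\mathbb Z^d$. Then there are orthogonal projectors $P_m,Q_m$ of rank at most $r$ such that $(I-P_m)L_m(a)(I-Q_m)$ is bounded in $m$ for every $a$.*

Removing these two spaces costs rank at most $2r$. With $r=103c$, this accounts for the constant in Theorem 1.

## 3 Examples

**Dependence on $c$.** The constant map $f(a)=I_c$ is $c$-additive. Every homomorphism vanishes at $0$, so the error at $0$ has rank $c$. Theorem 1 is therefore optimal up to the constant.

**Interpolation on a basis fails.** On $\mathbb Z^d$ with $d\ge2$, let $f(e_i)=e_ie_i^\top$ on the standard basis, and let $f=0$ elsewhere. This map is $3$-additive. The homomorphism that agrees with it on the basis is $a\mapsto\operatorname{diag}(a)$, whose error at $(1,\dots,1)$ has rank $d$. Thus $\chi$ must be estimated globally.

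**Free groups.** We adapt a construction of Rolli (2009). Let $G$ be free on $g,g'$. Put $E_k=e_ke_k^\top\in\mathbb C^{n\times n}$ for $1\le k\le n$, put $E_k=0$ for all other $k\ge0$, and put $E_{-k}=-E_k$. For a reduced word $w$, let $f(w)$ be the sum of $E_k$ over the maximal blocks $g^k$ of $w$.

In a product of two reduced words, blocks cancel in inverse pairs and at most one pair merges. The defect is thus zero or $E_{k+l}-E_k-E_l$, so $f$ is $3$-additive. Suppose a homomorphism $\chi$ is within rank $C$ of $f$. Its values are linear combinations of $\chi(g)$ and $\chi(g')$, so they have rank at most $2C+1$. But $f(gg'g^2g'\cdots g^ng')=I_n$, and hence $C\ge(n-1)/3$. Some assumption on $G$ is therefore necessary.

## 4 Application

### 4.1 Application to the integers

For $G=\mathbb Z$ the homomorphism can be given explicitly, and the field can be arbitrary of characteristic zero. The following result answers the question of Kazhdan and Ziegler.

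**Corollary 1.** *Let $V,W$ be vector spaces over a field of characteristic zero, and let $f:\mathbb Z\to\operatorname{Hom}(V,W)$ be $c$-additive. Then*
$$\operatorname{rank}\big(f(a)-af(1)\big)\le206c\qquad\text{for all }a\in\mathbb Z.$$

### 4.2 Application to finite groups

A finite group has no nonzero homomorphism into complex matrices, so stability means that $f$ itself has low rank. Here an average bound on the defect suffices.

**Corollary 2.** *Let $\Gamma$ be any finite group, let $f:\Gamma\to\mathbb C^{n\times p}$, and let $x,y$ be independent and uniform in $\Gamma$. Then*
$$\mathbb E\operatorname{rank}f(x)\le51\,\mathbb E\operatorname{rank}\delta(x,y).$$

This is a linearity test in the rank metric whose soundness depends neither on the group nor on the size of the matrices.

## 5 Discussion

We have shown that additivity of complex matrix-valued maps is stable in the rank metric, with a linear bound, on every countable abelian group. The main device is to discount joint row and joint column structure in a single optimization problem, whose first-order conditions allow an $L^2$ inequality to control rank. We have not optimized the constants, and in the two special cases of Section 1 the earlier constants are smaller.

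Several extensions remain open. First, the proof uses positivity and gives nothing in positive characteristic. Second, Theorem 1 does not cover uncountable groups or fields such as $\mathbb Q$, although Corollary 1 covers all fields of characteristic zero. Third, Section 3 suggests asking whether stability holds for all amenable groups. This would follow for finitely generated groups admitting a suitable replacement for Lemma 2 and the sampling scheme (3), but we do not know which groups do. Finally, it would be of interest to treat the multiplicative problem, where $f(ab)-f(a)f(b)$ has bounded rank.

# Supplement

Section S1 proves the statements of the main text. Section S2 proves two auxiliary lemmas.

## S1 Technical proofs

**Proof of Lemma 1.** Put $C_i=(I+Z_i^*Z_i)^{-1/2}$ and $H_i=Z_iC_i$. Then
$$A_i=I-C_i^2=H_i^*H_i,\qquad B_i=H_iH_i^*,\qquad S_i=H_iC_i.$$
Let $C=[C_1,C_2,C_3]$, $H=[H_1,H_2,H_3]$ and $D=\operatorname{diag}(A_1,A_2,A_3)$. Define the Hermitian $3p\times3p$ matrix
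$$K=3D+C^*C-2H^*H.$$

Let $v$ be in the kernel of $Z_1+Z_2+Z_3$, and let $w$ be the vector with blocks $w_i=C_i^{-1}v$. Then $Cw=3v$ and $Hw=0$, so
$$(Kw)_i=3(I-C_i^2)C_i^{-1}v+3C_iv=3w_i.$$
The map $v\mapsto w$ is injective. Hence $3$ is an eigenvalue of $K$ with multiplicity at least $p-\operatorname{rank}(\sum_iZ_i)$, and
$$\|K\|_F^2\ge9p-9\operatorname{rank}\Big(\sum_iZ_i\Big). \tag{S1}$$

On the other hand,
$$\|K\|_F^2=9\|D\|_F^2+\|CC^*\|_F^2+4\|HH^*\|_F^2+6\operatorname{tr}(DC^*C)-12\operatorname{tr}(DH^*H)-4\|HC^*\|_F^2.$$
We have $CC^*=3I-\sum_iA_i$, $HH^*=\sum_iB_i$ and $HC^*=\sum_iS_i$. Also
$$\operatorname{tr}(DC^*C)=\sum_i\big(\operatorname{tr}A_i-\|A_i\|_F^2\big),\qquad \operatorname{tr}(DH^*H)=\|D\|_F^2=\sum_i\|A_i\|_F^2.$$
After substitution the terms $\operatorname{tr}A_i$ cancel, leaving
$$\|K\|_F^2=9p-9\sum_i\|A_i\|_F^2+\Big\|\sum_iA_i\Big\|_F^2+4\Big\|\sum_iB_i\Big\|_F^2-4\Big\|\sum_iS_i\Big\|_F^2.$$
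Comparing with (S1) proves the lemma. ∎

**Proof of Lemma 2.** We use the inner product $\langle M,M'\rangle=\operatorname{Re}\operatorname{tr}(M^*M')$. Generate $\xi_k$ from $\omega_k=(s^{(k)},\gamma_k)$. Here $\gamma_k$ is its $\Gamma$-component, the $s^{(k)}_{ij}$ for $i\le d$, $j\le m$ are independent uniform signs, and the $i$-th coordinate of $\xi_k$ is $\sum_j(1+s^{(k)}_{ij})/2$.

Put $z_{ij}=(s^{(1)}_{ij}-s^{(2)}_{ij})/2$, so that $x_i=\sum_jz_{ij}$. For a set $U$ of index pairs, write $z_U$ and $s_U^{(k)}$ for the products over $U$, and define
$$\alpha_U=\mathbb E[z_U\varphi(x)],\qquad w_U=2^{|U|}\|\alpha_U\|_F^2.$$
The $z_U$ are orthogonal with $\mathbb Ez_U^2=2^{-|U|}$. Bessel's inequality therefore gives $\sum_Uw_U\le\mathbb E\|\varphi(x)\|_F^2$. Note that $w_\emptyset=\|\mathbb E\varphi(x)\|_F^2$.

We have $\mathbb E[s^{(1)}_U\mid z]=z_U$ and $\mathbb E[s^{(2)}_U\mid z]=(-1)^{|U|}z_U$. Given all the signs and either one of $\gamma_1,\gamma_2$, the $\Gamma$-component of $x$ is uniform. Expanding in the Walsh basis yields
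$$\mathbb E[\varphi(x)\mid\omega_1]=\sum_U\alpha_Us_U^{(1)},\qquad \mathbb E[\varphi(x)\mid\omega_2]=\sum_U(-1)^{|U|}\alpha_Us_U^{(2)}.$$

Any two of $x$, $y$, $x+y$ share exactly one $\omega_k$ and are conditionally independent given it. For the pairs $(x,x+y)$ and $(y,x+y)$, the shared $\xi_k$ occupies the same position in both differences. For $(x,y)$ it occupies opposite positions. Thus
$$\mathbb E\langle\varphi(x),\varphi(x+y)\rangle=\mathbb E\langle\varphi(y),\varphi(x+y)\rangle=\sum_U2^{-|U|}w_U,\qquad \mathbb E\langle\varphi(x),\varphi(y)\rangle=\sum_U(-2)^{-|U|}w_U.$$
Consequently,
$$\mathbb E\|\varphi(x)+\varphi(y)\pm\varphi(x+y)\|_F^2=3\,\mathbb E\|\varphi(x)\|_F^2+2\sum_U\big\{(-2)^{-|U|}\pm2\cdot2^{-|U|}\big\}w_U.$$

With the plus sign, the braces equal $3$ for $U=\emptyset$ and are at most $3/4$ otherwise. The right-hand side is then at most
$$3\,\mathbb E\|\varphi(x)\|_F^2+6w_\emptyset+\tfrac32\big(\mathbb E\|\varphi(x)\|_F^2-w_\emptyset\big),$$
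which is (a).

For (b), permuting $z_{i1},\dots,z_{im}$ leaves $x$ unchanged, so $\alpha_{\{(i,j)\}}=m^{-1}\mathbb E[x_i\varphi(x)]=0$. With the minus sign, the braces are at least $-1$ whenever $|U|\ne1$. The right-hand side is then at least $\mathbb E\|\varphi(x)\|_F^2$. ∎

**Proof of Lemma 3.** Write $h=f-\chi$. Since $\ell\ge0$, we have $\ell\ge\ell/12$, and Lemma S.1(b) gives
$$J\ge\tfrac1{12}\,\mathbb E\,\ell(t\,h(x))-\tfrac{17c}2\log t. \tag{S2}$$
Each basis vector $e_i$ of $\mathbb Z^d$ is in the support of $x$, so (S2) shows that $\chi$ is bounded on sublevel sets of $J$. We also have
$$J\ge-\tfrac16\log|\det X\det Y|-\tfrac{17c}2\log T,$$
and $|\det X|,|\det Y|\le1$. Hence both determinants are bounded away from zero on sublevel sets. These sets are therefore compact, and the continuous function $J$ has a minimizer.

We now differentiate along feasible directions using Lemma S.1(a). Write $A,B,S$ for the values at $Z(x)$.

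(a) For a unit vector $v$ and small $s\ge0$, the matrix $Y(I-svv^*)$ is feasible. The derivative of $J$ at $s=0$ is $-2v^*(\mathbb EA)v+1/6$, and it must be nonnegative. Hence $\mathbb EA\preceq I/12$. Using $(I-suu^*)X$ gives $\mathbb EB\preceq I/12$ in the same way.

(b) Replace $\chi(a)$ by $\chi(a)+sa_iM$, for real $s$ and any matrix $M$. The derivative $-2t\operatorname{Re}\operatorname{tr}\{\mathbb E[x_iS]^*XMY\}$ must vanish. Since $XMY$ ranges over all matrices, $\mathbb E[x_iS]=0$.

(c) If $t<T$, then $t(1+s)$ is feasible for small $s\ge0$. The derivative $2\,\mathbb E\operatorname{tr}A-17c/2$ must be nonnegative. ∎

**Proof of Proposition 1.** At a minimizer, write $A,B,S$ for the values at $Z(x)$, and put
$$\tau=\mathbb E\operatorname{tr}A,\qquad \nu=\mathbb E\|A\|_F^2.$$
By (2), $\mathbb E\operatorname{tr}B=\tau$, $\mathbb E\|B\|_F^2=\nu$ and $\mathbb E\|S\|_F^2=\tau-\nu$. By Lemma 3(a), both $\|\mathbb EA\|_F^2$ and $\|\mathbb EB\|_F^2$ are at most $\tau/12$.

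Apply Lemma 1 to $Z_1=Z(x)$, $Z_2=Z(y)$ and $Z_3=-Z(x+y)$. Their sum is $-tX\delta(x,y)Y$, which has expected rank at most $c$. Since $A$ and $B$ are even, Lemma 2(a) gives
$$\mathbb E\Big\|\sum_iA_i\Big\|_F^2\le\tfrac92\Big(\nu+\frac\tau{12}\Big),\qquad \mathbb E\Big\|\sum_iB_i\Big\|_F^2\le\tfrac92\Big(\nu+\frac\tau{12}\Big).$$
Since $S$ is odd, Lemmas 2(b) and 3(b) give $\mathbb E\|\sum_iS_i\|_F^2\ge\tau-\nu$. Taking expectations in Lemma 1,
$$9c\ \ge\ 27\nu+4(\tau-\nu)-\tfrac{45}2\Big(\nu+\frac\tau{12}\Big)\ =\ \tfrac{17}8\tau+\tfrac12\nu.$$
Therefore
$$\tau\le\frac{72c}{17}<\frac{17c}4, \tag{S3}$$
and Lemma 3(c) forces $t=T$.

The point $(t,X,Y,\chi)=(1,I,I,0)$ is feasible, with objective value $\mathbb E\ell(f(x))$. Combining this with (S2) at $t=T$ proves the stated bound. ∎

**Proof of Remark 1.** Let $Q$ project onto the span of the right singular vectors of $Y$ with singular value below one. Then $Y(I+sQ)$ is feasible for small $s\ge0$, so $2\,\mathbb E\operatorname{tr}(AQ)-\frac16\operatorname{rank}Q\ge0$. By (S3), $\operatorname{rank}Q\le12\tau<51c$. The argument for $X$ is the same. ∎

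**Proof of Proposition 2.** Fix $m$ and put $\eta=1/m$. For $T>1/\eta$, every matrix $Z$ satisfies $\ell(TZ)\ge2N_\eta(Z)\log(T\eta)$. By Proposition 1, a minimizer of (4) satisfies
$$\mathbb EN_\eta\big(f(x)-\chi(x)\big)\le\frac{102c\log T+12\,\mathbb E\ell(f(x))}{2\log(T\eta)}.$$
The right-hand side tends to $51c$ as $T\to\infty$. We may therefore choose $\chi_m$ so that $h_m=f-\chi_m$ has $\mathbb EN_\eta(h_m(x))\le51c+\eta$.

For fixed $a\in G$ we have $h_m(a)=h_m(x+a)-h_m(x)-\delta(x,a)$. By (1),
$$N_{2\eta}(h_m(a))\le N_\eta(h_m(x+a))+N_\eta(h_m(x))+c.$$
Let $\varepsilon_m(a)$ be the total variation distance between the laws of $x+a$ and $x$. Taking expectations and using $0\le N_\eta\le n$,
$$N_{2/m}(h_m(a))\le103c+2/m+n\,\varepsilon_m(a).$$

The $\Gamma$-component of $x$ is uniform. Its integer coordinates are independent centered $\mathrm{Binomial}(2m,1/2)$ variables. By unimodality, a unit shift moves such a law by $\binom{2m}m4^{-m}$ in total variation. Hence
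$$\varepsilon_m(a)\le\binom{2m}m4^{-m}\sum_i|a_i|\to0.$$
Since $N_{2/m}(h_m(a))$ is an integer, it is at most $103c$ for all large $m$. This says that $\sigma_{103c+1}(h_m(a))\le2/m$. ∎

**Proof of Lemma 4.** Let $q=\min(n,p)$. If $r\ge q$, take one of the projectors to be the identity and the other to be zero. So assume $r<q$. All constants in $O(\cdot)$ below are independent of $m$.

Put $\pi_j(Z)=\sigma_1(Z)\cdots\sigma_j(Z)$, with $\pi_0=1$. This quantity is unitarily invariant and bounds the modulus of every $j\times j$ minor of $Z$. Let $\Lambda=\{0,\dots,q\}^d$. For each $m$, choose $j\in\{0,\dots,r\}$ and $a^0\in\Lambda$ to maximize $\pi_j(L_m(a^0))$, and call the maximum $w\ge1$. Since $\sigma_{r+1}(L_m(a))=O(1)$ on the finite set $\Lambda$,
$$\pi_k(L_m(a))=O(w)\qquad\text{for all }k\le q,\ a\in\Lambda. \tag{S4}$$

Take a full singular value decomposition $L_m(a^0)=U\Sigma V^*$ with singular values $\sigma_k$, and set $R(a)=U^*L_m(a)V$. Then $\sigma_1\cdots\sigma_j=w$, and (S4) gives $\sigma_{j+1}=O(1)$.

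Each minor of $R(a)$ is a polynomial in $a$ of degree at most $q$, and it is $O(w)$ on $\Lambda$ by (S4). Interpolation on $\Lambda$ shows that its coefficients are $O(w)$. Hence so are its partial derivatives at $a^0$.

Fix $i$, let $E=R(e_i)$, and differentiate in the direction $e_i$ at $a^0$. The derivative of the leading $j\times j$ minor is $w\theta$, where $\theta=\sum_{k\le j}E_{kk}/\sigma_k$. Thus $\theta=O(1)$.

For $\alpha,\beta>j$, consider the minor with rows $1,\dots,j,\alpha$ and columns $1,\dots,j,\beta$. At $a^0$ this submatrix is $\operatorname{diag}(\sigma_1,\dots,\sigma_j,\Sigma_{\alpha\beta})$, so the derivative of the minor is $w(E_{\alpha\beta}+\theta\,\Sigma_{\alpha\beta})$. Since $|\Sigma_{\alpha\beta}|\le\sigma_{j+1}=O(1)$, we obtain $E_{\alpha\beta}=O(1)$.

Let $P_m$ and $Q_m$ project onto the spans of the first $j$ columns of $U$ and of $V$. We have shown that $(I-P_m)L_m(e_i)(I-Q_m)=O(1)$ for each $i$. Linearity completes the proof. ∎

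**Proof of Theorem 1.**

*Finitely generated groups and finite matrices.* Write $G=\mathbb Z^d\times\Gamma$ and $r=103c$, and take $\chi_m$ from Proposition 2. For each $a$,
$$\sigma_{r+1}(\chi_m(a))\le\|f(a)\|+\sigma_{r+1}(f(a)-\chi_m(a))$$
is bounded in $m$. Lemma 4 therefore applies to the linear extensions of the $\chi_m$.

Along a subsequence, $P_m\to P$ and $Q_m\to Q$, where $P$ and $Q$ have rank at most $r$. Along a further subsequence, the homomorphisms $(I-P_m)\chi_m(I-Q_m)$ converge to a homomorphism $\chi$. Then
$$(I-P)f(a)(I-Q)-\chi(a)=\lim_m\,(I-P_m)\{f(a)-\chi_m(a)\}(I-Q_m).$$
The $(r+1)$-th singular value of the matrices on the right tends to zero, so the limit has rank at most $r$. Moreover,
$$f(a)-(I-P)f(a)(I-Q)=Pf(a)+(I-P)f(a)Q$$
has rank at most $2r$. Thus $\operatorname{rank}(f(a)-\chi(a))\le3r=309c$.

*General case.* There are countably many defects, each of finite rank. They therefore lie in $W_0\otimes V_0\subset\operatorname{Hom}(V,W)$, for some subspaces $W_0\subset W$ and $V_0\subset V^*$ of at most countable dimension. Let $\Pi$ be a linear projection of $\operatorname{Hom}(V,W)$ onto $W_0\otimes V_0$. Then $f-\Pi f$ is a homomorphism, and $\Pi f$ has the same defect as $f$. So we may assume that $f=\Pi f$.

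Choose bases of $W_0$ and $V_0$, indexed by $\mathcal I$ and $\mathcal J$. Each $f(a)$ becomes a finitely supported $\mathcal I\times\mathcal J$ matrix, and ranks are unchanged. Introduce unknowns $\tilde\chi(a)_{ij}$ for $a\in G$, $i\in\mathcal I$, $j\in\mathcal J$. Impose the polynomial equations stating that $\tilde\chi$ is additive and that all minors of order $309c+1$ of each $f(a)-\tilde\chi(a)$ vanish.

Any finitely many of these equations involve only a finitely generated subgroup and a finite block of entries. They have a common solution by the first part. By Lemma S.2, the whole system has a complex solution.

Each $f(a)-\tilde\chi(a)$ is then a sum of at most $309c$ outer products in $\mathbb C^{\mathcal I}\otimes\mathbb C^{\mathcal J}$. In particular, $\tilde\chi(a)$ belongs to this tensor product. Let $\Pi_1$ and $\Pi_2$ be linear projections of $\mathbb C^{\mathcal I}$ and $\mathbb C^{\mathcal J}$ onto their finitely supported sequences, identified with $W_0$ and $V_0$. The map $\chi=(\Pi_1\otimes\Pi_2)\tilde\chi$ is a homomorphism into $\operatorname{Hom}(V,W)$. Finally,
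$$f(a)-\chi(a)=(\Pi_1\otimes\Pi_2)\{f(a)-\tilde\chi(a)\}$$
has rank at most $309c$. ∎

**Proof of Corollary 1.** Let $\mathbb F$ be the field, and suppose that $f(a)-af(1)$ has rank at least $q$, with $q$ finite. Choose linear maps $\mathbb F^q\to V$ and $W\to\mathbb F^q$ whose composition with this operator is invertible. Composing all values of $f$ with the same two maps gives a $c$-additive map into $\mathbb F^{q\times q}$. Its entries generate a countable field of characteristic zero. Such a field embeds in $\mathbb C$, and the embedding preserves ranks.

We may thus assume that $f$ takes values in $\mathbb C^{q\times q}$ and that $f(a)-af(1)$ is invertible. Take $\chi_m$ from Proposition 2 and put $h_m=f-\chi_m$. For every $m$,
$$f(a)-af(1)=h_m(a)-a\,h_m(1).$$
Each of the two terms on the right is at distance $o(1)$ from a matrix of rank at most $103c$. The matrices of rank at most $206c$ form a closed set, so $q\le206c$. ∎

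**Proof of Corollary 2.** Take $d=0$. Then $x$ and $y$ in (3) are independent and uniform, and $\chi=0$. Apply Proposition 1 with any real $c>\mathbb E\operatorname{rank}\delta(x,y)$. Divide by $2\log T$ and let $T\to\infty$. Since $\ell(TZ)/(2\log T)\to\operatorname{rank}Z$, we obtain $\mathbb E\operatorname{rank}f(x)\le51c$. Now let $c$ decrease to $\mathbb E\operatorname{rank}\delta(x,y)$. ∎

## S2 Additional lemmas

**Lemma S.1.** *Let $Z,\Delta\in\mathbb C^{n\times p}$.*

(a) $\ \frac{d}{ds}\ell(Z+s\Delta)\big|_{s=0}=2\operatorname{Re}\operatorname{tr}\{S(Z)^*\Delta\}$.

(b) *If $X,Y$ are invertible with $\|X\|,\|Y\|\le1$, then* $\ \ell(XZY)\ge\ell(Z)+2\log|\det X\det Y|$.

**Proof.** The derivative in (a) equals $\operatorname{tr}\{(I+Z^*Z)^{-1}(\Delta^*Z+Z^*\Delta)\}$, which is the stated expression. For (b), $I\succeq Y^*Y$ gives $I+Y^*Z^*ZY\succeq Y^*(I+Z^*Z)Y$. Hence $\ell(ZY)\ge\ell(Z)+2\log|\det Y|$. Since $\ell(Z)=\ell(Z^*)$, the same bound applies to multiplication on the left. ∎

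The second lemma is a case of the Nullstellensatz of Lang (1952). We include its short proof.

**Lemma S.2.** *A system of complex polynomial equations in countably many unknowns has a complex solution if every finite subsystem has one.*

**Proof.** The ideal generated by the system does not contain $1$, since such a relation would involve only finitely many equations. It therefore lies in a maximal ideal. The residue field has at most countable dimension over $\mathbb C$. If it contained an element $z\notin\mathbb C$, then $z$ would be transcendental, and the uncountably many elements $1/(z-\lambda)$, $\lambda\in\mathbb C$, would be linearly independent. So the residue field is $\mathbb C$, and the images of the unknowns form a solution. ∎
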